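\documentclass[12pt,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\He}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lt}{\mathsf{L}}
\newcommand{\Rt}{\mathsf{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pf}{{\bf Proof. }}
\newcommand{\qd}{\ $\blacksquare$\medskip}
\newtheorem{theo}{\indent Theorem}[section]
\newtheorem{prop}[theo]{\indent Proposition}
\newtheorem{lem}[theo]{\indent Lemma}
\newtheorem{cor}[theo]{\indent Corollary}
\newtheorem{df}{\indent Definition}

\begin{document}

\title{\bf On Langton's ant on a random board}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Langton's ant, and the generalized ants with any number of colours,
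when the initial colours of the cells of $\Z^2$ are independent and identically
distributed. We prove that if every colour has positive probability, then almost
surely the ant has zero speed and visits every row and every column infinitely
often. If the colours are equally likely, then almost surely the ant stays within
distance $n^{1-\ep}$ of the origin during its first $n$ steps, for an explicit
$\ep>0$ and all large $n$. This power bound is also obtained for lattice gases of
flipping mirrors and flipping rotators at any positive density.
\end{abstract}

\section{Introduction}

Let $\He=\{\pm e_1,\pm e_2\}$ be the set of unit vectors of $\Z^2$, called
{\em headings}, and let $\theta$ be the counterclockwise quarter-turn. Fix a word
$w=w_0\ldots w_{k-1}$ in the letters $\Lt,\Rt$, in which both letters occur. For a
colour $c\in\Z/k\Z$ put $\tau_c=\theta$ if $w_c=\Lt$ and $\tau_c=\theta^{-1}$ if
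$w_c=\Rt$. A {\em board} is a function $\omega:\Z^2\to\Z/k\Z$. The {\em ant} with
rule $w$ starts at $X_0=0$, with a heading $\xi_0\in\He$, on a board
$\omega_0=\omega$, and moves according to
\[
\xi_{n+1}=\tau_{\omega_n(X_n)}\xi_n,\qquad X_{n+1}=X_n+\xi_{n+1},\qquad
\omega_{n+1}=\omega_n+\mathbf{1}_{\{X_n\}}\pmod k.
\]
Thus it turns as the colour of its cell prescribes, advances that colour, and
steps forward. The rule $\Lt\Rt$ is the ant of C.~G.~Langton \cite{La}. Longer
rules were considered in \cite{GPST}.

By a {\em random board} we mean a board with independent colours having a common
law $\pi$ which charges every colour. The board is {\em uniform} if $\pi$ is
uniform. We write
\[
X_n^*=\max_{0\le t\le n}\|X_t\|_\infty .
\]

Few facts about the trajectory are known. In \cite{BT} L.~A.~Bunimovich and
S.~E.~Troubetzkoy showed that Langton's ant is unbounded on every board, and in
\cite{Et} K.~R.~Etse estimated how long it can stay in a rectangle. In \cite{GMG}
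A.~Gajardo, A.~Moreira and E.~Goles showed that it is capable of universal
computation. On a board of one colour it eventually escapes with positive speed
along a periodic ``highway''. The same is conjectured for all finite perturbations
of that board (see \cite{GLR}).

Random boards appear in kinetic theory, where Langton's ant is the Lorentz lattice
gas of flipping rotators, a relative of the models of Th.~W.~Ruijgrok and
E.~G.~D.~Cohen \cite{RC}. The simulations of F.~Wang and E.~G.~D.~Cohen \cite{WC}
indicate diffusive motion on the fully occupied square lattice. However,
randomness and rotational symmetry alone do not prevent ballistic motion. In
\cite{GBCB} P.~Grosfils, J.~P.~Boon, E.~G.~D.~Cohen and L.~A.~Bunimovich proved
that the same particle on the triangular lattice runs off along a strip, with mean
speed $1/8$, whatever the distribution of the rotators. On the square lattice, as
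far as we know, it has been open whether the speed is zero, and no estimate better
than $X_n^*=O(n)$ has been available.

Our purpose is to prove, for every rule, that almost surely $X_n^*=o(n)$ on every
random board (Theorem~\ref{speed}) and $X_n^*=O(n^{1-\ep})$ on the uniform board
(Corollary~\ref{ant}). The exponent $\ep$ is very small. We do not reach the
diffusive order $\sqrt n$, and the highway conjecture, which concerns a countable
set of boards, is not affected.

\section{Flux of a stationary walk}

This section isolates the properties of the ant on the uniform board that we need,
and reduces the estimate of $X_n^*$ to an estimate of the probability of crossing
a strip.

Let $(\xi_t)_{t\in\Z}$ be a random sequence of headings. Define the walk
$(X_t)_{t\in\Z}$ by $X_0=0$ and $X_t-X_{t-1}=\xi_t$. A {\em path} is a finite
sequence of headings $\gamma=(\gamma_0,\ldots,\gamma_n)$, $n\ge0$. Its {\em cells}
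are the points $\gamma_1+\ldots+\gamma_i$, $0\le i<n$. So $\gamma_0$ is the heading
with which the first cell is entered, and the last step is not followed by a cell.
The {\em weight} of $\gamma$ is
\[
W(\gamma)=4\,\PP(\xi_0=\gamma_0,\ldots,\xi_n=\gamma_n).
\]
If $\gamma'=(\gamma'_0,\ldots,\gamma'_m)$ and $\gamma_0'=\gamma_n$, we put
$\gamma\gamma'=(\gamma_0,\ldots,\gamma_n,\gamma'_1,\ldots,\gamma'_m)$. This
concatenation is called {\em disjoint} if no cell of $\gamma'$, translated by
$\gamma_1+\ldots+\gamma_n$, is a cell of $\gamma$.

\begin{df}{\em
Let $\kappa>0$. The walk is} $\kappa$-admissible {\em if
\begin{itemize}
\item[(A1)] the sequence $(\xi_t)$ is stationary;
\item[(A2)] the sequences $(\theta\xi_t)$ and $(\xi_t)$ have the same law;
\item[(A3)] $W(\gamma\gamma')=W(\gamma)W(\gamma')$ for every disjoint concatenation;
\item[(A4)] $W(e,e')\ge\kappa$ for all perpendicular $e,e'\in\He$.
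\end{itemize}}
\end{df}

By (A2) the heading $\xi_0$ is uniform. Hence $W$ is a probability conditioned on
$\xi_0$, and $\kappa\le1$.

\begin{lem}\label{adm}
If the board is uniform and $\xi_0$ is uniform and independent of it, then the
trajectory of the ant is the forward half of a $(1/k)$-admissible walk.
\end{lem}

\pf Seen from the ant, one step is a map $S$ of $\He\times(\Z/k\Z)^{\Z^2}$ which is
the composition of two maps. The first replaces the pair $(e,c)$, where
$c=\omega(0)$, by $(\tau_ce,c+1)$. The second translates the board by the new
heading. Both are bijections preserving the uniform product measure. Taking for
$\xi_t$ the first coordinate of $S^t(\xi_0,\omega)$, $t\in\Z$, we get (A1).
Rotating the board and the initial heading rotates the trajectory, which gives (A2).

Given $\xi_0=\gamma_0$, the ant follows $\gamma$ if and only if, for each cell $z$
of $\gamma$, the successive turns of $\gamma$ at $z$ are those prescribed by
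$\tau_{\omega(z)},\tau_{\omega(z)+1},\ldots$ For each $z$ this is a condition on the
single colour $\omega(z)$. Therefore $W(\gamma)$ is a product over the cells, in
which the factor of $z$ depends only on the passages of $\gamma$ through $z$. This
proves (A3). Finally, (A4) holds because both letters occur in $w$.\qd

Until the end of Section~\ref{decay} we consider an arbitrary $\kappa$-admissible
walk. Stationarity will be used through the {\em mass transport principle}. Let
$F(s,t)\ge0$ be functions of $(\xi_i)$ such that $F(s+1,t+1)$ is obtained from
$F(s,t)$ by shifting the sequence. Then $\EE F(0,t)=\EE F(-t,0)$, and so
\begin{equation}\label{mtp}
\EE\sum_{t\in\Z}F(0,t)=\EE\sum_{s\in\Z}F(s,0).
\end{equation}

Denote by $x,y$ the coordinate functions and set
\[
\Lambda=\{\pm x,\ \pm y,\ \pm(x+y),\ \pm(x-y)\}.
\]
For $f\in\Lambda$ the integer $f_t=f(X_t)$ is called the {\em level} at time $t$.
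It changes by at most one at each step. All intervals of time are intervals of
integers.

\begin{df}{\em
Let $f\in\Lambda$ and let $b\ge0$ be an integer. An interval $[s,t]$ is an}
$f$-bridge of span $b$ {\em if
\[
f_{s-1}=f_s-1,\qquad f_t=f_s+b,\qquad f_s\le f_i<f_t\ \mbox{ for }\ s\le i<t.
\]
The probability $q_f(b)$ that an $f$-bridge of span $b$ starts at time $0$ is
called the} flux {\em in the direction $f$ at scale $b$.}
\end{df}

A bridge of span $0$ is a single time at which the level has just increased. In
particular $q_f(0)\ge1/4$. Bridges are borrowed from the theory of the
self-avoiding walk \cite{HW,Ke}, although ours may intersect themselves.

\begin{lem}\label{basic}
Fix $f\in\Lambda$ and $b\ge0$, and consider $f$-bridges.
\begin{itemize}
\item[\rm(i)] At most one bridge of span $b$ starts at a given time, and at most
one ends at a given time.
\item[\rm(ii)] If $0\le b'\le b$, a bridge of span $b$ contains a bridge of span
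$b'$ with the same start (its {\em initial part} of span $b'$) and one with the same
end (its {\em final part} of span $b'$). Hence $q_f$ is nonincreasing.
\item[\rm(iii)] A given time lies in $[s,t)$ for at most $b$ bridges $[s,t]$ of
span $b$.
\item[\rm(iv)] If $s<t$ and $\lambda$ is an integer with $f_s<\lambda\le f_t-b$,
then $(s,t]$ contains a bridge of span $b$ starting at level $\lambda$. It starts
just after the last visit to the level $\lambda-1$ in $[s,t]$.
\end{itemize}
\end{lem}

\pf If $[s,t]$ is a bridge of span $b$, then $t$ is the first visit to the level
$f_s+b$ from time $s$ on, and $s-1$ is the last visit to the level $f_t-b-1$ before
$t$. This gives (i). The same descriptions with $b'$ in place of $b$ define the two
parts in (ii). If $i\in[s,t)$, then $f_i-b<f_s\le f_i$ and $s-1$ is the last visit to
the level $f_s-1$ before $i$, which gives (iii). In (iv), after the last visit to
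$\lambda-1$ the level remains at least $\lambda$ until time $t$, and it reaches
$\lambda+b$ by then.\qd

We identify a bridge $[s,t]$ with the path $(\xi_s,\ldots,\xi_t)$. Let $\A$ be a
family of $f$-bridges of a fixed span. By (A1) and Lemma~\ref{basic}(i), the number
\[
|\A|=\frac14\sum_{\gamma\in\A}W(\gamma)
\]
is both the probability that a bridge from $\A$ starts at time $0$ and the
probability that one ends at time $0$. We call it the {\em rate} of $\A$.

\begin{theo}\label{fluxdisp}
For all $n,b\ge1$ we have $\EE X_n^*\le4(b+n\,q_x(b))$.
\end{theo}

\pf Let $m=\max_{0\le t\le n}x_t$. Apply Lemma~\ref{basic}(iv) between time $0$ and
a time at which this maximum is attained. For each level $1\le\lambda\le m-b$ we
obtain an $x$-bridge of span $b$ which starts at that level, at a time in $[1,n]$.
These times are distinct, so $\EE m\le b+n\,q_x(b)$. By (A2) the same bound holds
for $-x$, $y$ and $-y$, and $X_n^*$ is at most the sum of the four maxima.\qd

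It remains to prove that the flux decays like a power of the scale. This is done in
Sections~\ref{peaks}--\ref{decay} as follows.
\begin{itemize}
\item The loss of flux from one scale to the next dominates the rate at which the
walk turns back.
\item If the walk rarely turns back, then in a suitable direction it has many
bridges drifting to the left and many drifting to the right.
\item By (A3) such bridges follow one another often, and this makes the walk turn
back in the perpendicular direction.
\end{itemize}
Consequently a fixed fraction of the mean flux is lost whenever the scale is
multiplied by a fixed constant.

\section{Peaks}\label{peaks}

\begin{df}{\em
Let $f\in\Lambda$ and $h\ge1$. A time $t$ is an} $(f,h)$-peak {\em if there are
$t_1<t<t_2$ such that
\[
f_{t_1}=f_{t_2}=f_t-h,\qquad f_i<f_t\ \mbox{ for }\ t_1\le i<t,\qquad
f_i\le f_t\ \mbox{ for }\ t\le i\le t_2.
\]
By $\rho_f(h)$ we denote the probability that $0$ is an $(f,h)$-peak.}
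\end{df}

Clearly $\rho_f$ is nonincreasing.

\begin{lem}\label{three}
If $i<j<l$ and $f_j\ge\max(f_i,f_l)+h$, then the interval $(i,l)$ contains an
$(f,h)$-peak.
\end{lem}

\pf Take the first time at which the level attains its maximum over $[i,l]$.\qd

\begin{lem}\label{loss}
For every $h\ge1$ we have $\rho_f(h)\le q_f(h-1)-q_f(h)$.
\end{lem}

\pf Let $t$ be an $(f,h)$-peak, with $t_1,t_2$ as in the definition.
Lemma~\ref{basic}(iv), applied to $[t_1,t]$ and $\lambda=f_t-h+1$, gives an
$f$-bridge $[s,t]$ of span $h-1$. On $[s,t_2]$ the level never exceeds $f_s+h-1$, and
$f_{t_2}=f_s-1$. So a bridge of span $h-1$ starts at $s$, but no bridge of span $h$
does. The map $t\mapsto s$ is injective by Lemma~\ref{basic}(i), and the claim
follows from (\ref{mtp}).\qd

Set
\[
Q(b)=\sum_{f\in\Lambda}q_f(b),\qquad \rho(h)=\sum_{f\in\Lambda}\rho_f(h),\qquad
M(h)=\frac1h\sum_{b=0}^{h-1}Q(b).
\]
Since $Q$ is nonincreasing, $M$ is nonincreasing and $Q(h)\le M(h)$. Moreover $M$
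is positive and $M(1)=Q(0)=3$.

\begin{cor}\label{meanloss}
For every $h\ge1$ we have $h\rho(h)\le2(M(h)-Q(h))$.
\end{cor}

\pf By Lemma~\ref{loss},
\[
h(M(h)-Q(h))=\sum_{j=1}^hj\,(Q(j-1)-Q(j))\ge\sum_{j=1}^hj\rho(j)\ge
\frac{h^2}2\rho(h).\ \blacksquare
\]

\section{Bridges without peaks}

Throughout this section and the next one, $h\ge1$ is a fixed integer and
\[
a=60h,\qquad D=2000h.
\]
A pair $(f,g)$ of elements of $\Lambda$ is {\em orthogonal} if
$g=f\circ\theta^{\pm1}$. There are $16$ such ordered pairs. We say that $g$
{\em rises} on an interval if the interval contains times $i<j$ with
$g_j-g_i\ge h$. For an orthogonal pair $(f,g)$ we introduce two families of
$f$-bridges of span $2a$:
\begin{itemize}
\item $\A(f,g)$ consists of those for which $g$ rises on the final part of span $a$;
\item $\B(f,g)$ consists of those for which $g$ rises on the initial part of span
$a-1$.
\end{itemize}
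The quarter-turn which carries $g$ to $f$ carries $f$ to $-g$. Thus (A2) gives
\begin{equation}\label{rot}
|\B(g,f)|=|\B(f,-g)|.
\end{equation}
A bridge $[s,t]$ of span $D$, in any direction from $\Lambda$, will be called
{\em straight} if $[s,t)$ contains no $(\ell,h)$-peak for any $\ell\in\Lambda$.

\begin{lem}\label{geom}
For every straight bridge $[s,t]$ there is an orthogonal pair $(f,g)$ such that at
least $h$ bridges from $\A(f,g)$ and at least $h$ bridges from $\B(g,f)$ start in
$[s,t)$.
\end{lem}

\pf Write $\Delta\ell=\ell_t-\ell_s$. We claim that every $\ell\in\Lambda$ with
$\Delta\ell\ge0$ satisfies
\begin{equation}\label{mono}
\ell_j>\ell_i-2h\qquad\mbox{for }s\le i\le j\le t.
\end{equation}
Otherwise $(\ell_i-\ell_s)+(\ell_t-\ell_j)\ge2h$, so one of the two brackets is at
least $h$. If it is the first, Lemma~\ref{three} applied to $s<i<j$ gives an
$(\ell,h)$-peak. If it is the second, the same lemma applied to $i<j<t$ gives a
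$(-\ell,h)$-peak. Both are excluded.

Choose an orthogonal pair $x',y'$ from $\{\pm x,\pm y\}$ with
$\Delta x'\ge\Delta y'\ge0$, and put $u=x'+y'$, $v=x'-y'$. Then (\ref{mono}) holds
for $x',y',u,v$. Moreover $\Delta u=|\Delta x|+|\Delta y|\ge D$. Set
\[
(f,g)=\left\{
\begin{array}{ll}
(x',y')&\mbox{if }\ \Delta y'\ge\Delta v,\\
(u,v)&\mbox{if }\ \Delta y'<\Delta v.
\end{array}\right.
\]
Since $\Delta u=2\Delta y'+\Delta v$, in both cases
\[
D\le3\Delta g\qquad\mbox{and}\qquad\Delta f\le3\Delta g.
\]
The difference $f-g$ is $v$ or $2y'$, so (\ref{mono}) yields
\begin{equation}\label{dom}
f_j-f_i>g_j-g_i-4h\qquad\mbox{for }s\le i\le j\le t.
\end{equation}

Next we find a short interval, far from both ends, on which $f$ and $g$ both rise.
Let $N=\lfloor\Delta g/(5h)\rfloor$, so that $N\ge133$. For $0\le l\le N$ let $t_l$
be the first time in $[s,t]$ at which $g$ has level $g_s+5hl$. Put
$l_1=\lceil N/3\rceil$ and $l_2=\lfloor2N/3\rfloor$. Then $l_2-l_1\ge(N-4)/3$, and by
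(\ref{mono})
\[
f_{t_{l_2}}-f_{t_{l_1}}<\Delta f+4h<(15N+19)h.
\]
As $3(15N+19)\le50(N-4)$, there is $l\in[l_1,l_2)$ for which the interval
$[i,j]=[t_l,t_{l+1}]$ satisfies $f_j-f_i\le50h$. We have $g_j-g_i=5h$, and both
$g_i-g_s$ and $g_t-g_j$ are at least $5hN/3>220h$. Together with (\ref{dom}) this
shows that, for $\ell=f$ and for $\ell=g$,
\begin{equation}\label{middle}
h\le\ell_j-\ell_i\le50h,\qquad\ell_i-\ell_s\ge2a,\qquad\ell_t-\ell_j\ge2a.
\end{equation}

Let $\lambda$ be an integer with
\[
f_j+2h-2a\le\lambda\le f_i-2h-a.
\]
By (\ref{middle}) there are at least $6h$ such integers, and each satisfies
$f_s<\lambda\le f_t-2a$. Consider the $f$-bridge of span $2a$ starting at level
$\lambda$ given by Lemma~\ref{basic}(iv). By (\ref{mono}), the level of $f$ exceeds
$\lambda+a$ on $[i,t]$ and is less than $\lambda+2a$ on $[s,j]$. Hence the final part
of span $a$ of this bridge contains $[i,j]$. Since $g$ rises on $[i,j]$, the bridge
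belongs to $\A(f,g)$.

Similarly, there are at least $6h$ integers $\lambda$ with
\[
g_j+2h-a+1\le\lambda\le g_i-2h,
\]
and each satisfies $g_s<\lambda\le g_t-2a$. The level of $g$ exceeds $\lambda$ on
$[i,t]$ and is less than $\lambda+a-1$ on $[s,j]$. So the $g$-bridge of span $2a$
given by Lemma~\ref{basic}(iv) contains $[i,j]$ in its initial part of span $a-1$.
Since $f$ rises on $[i,j]$, this bridge belongs to $\B(g,f)$.\qd

\begin{cor}\label{many}
If $16D\rho(h)\le Q(D)$, then there is an orthogonal pair $(f,g)$ such that
\[
|\A(f,g)|\ge10^{-6}Q(D)\qquad\mbox{and}\qquad|\B(f,-g)|\ge10^{-6}Q(D).
\]
\end{cor}

\pf We count bridges of span $D$ together with their directions. The expected
number of them starting at time $0$ is $Q(D)$. By Lemma~\ref{basic}(iii), a given
time lies in $[s,t)$ for at most $8D$ of them. Let every bridge which is not
straight send a unit mass from its start to each peak in $[s,t)$. By (\ref{mtp}),
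the expected number of such bridges starting at $0$ is at most
$8D\rho(h)\le Q(D)/2$.

Therefore, for some orthogonal pair $(f,g)$, the expected number of straight
bridges which start at $0$ and satisfy the conclusion of Lemma~\ref{geom} with this
pair is at least $Q(D)/32$. Let each of them send a unit mass from its start to
every time in $[s,t)$ at which a bridge from $\A(f,g)$ starts. Now (\ref{mtp}) gives
\[
h\,Q(D)/32\le8D\,|\A(f,g)|,
\]
that is, $|\A(f,g)|\ge Q(D)/512000$. The same argument applies to $\B(g,f)$, and it
remains to use (\ref{rot}).\qd

\section{Concatenation of bridges}

Here we glue bridges with opposite drifts in order to produce peaks. The idea of
contradicting ballistic behaviour by bending a path at the points where it splits
into bridges is due to H.~Duminil-Copin and A.~Hammond \cite{DH}, who applied it to
the self-avoiding walk (see \cite{KP,APPP} for quantitative versions). We combine it
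with stationarity and a second moment estimate, which lets us work at a single
scale with constants independent of that scale.

Consecutive $f$-bridges have their cells in disjoint sets of levels. So their
concatenation is disjoint and is again an $f$-bridge. If $\A_1,\A_2$ are families
of $f$-bridges, each of a fixed span, then (A3) gives
\begin{equation}\label{two}
\PP(\mbox{a bridge from $\A_1$ ends at $0$, one from $\A_2$ starts at $0$})
=\frac14\sum W(\gamma)W(\gamma'),
\end{equation}
where the sum runs over the pairs $\gamma\in\A_1$, $\gamma'\in\A_2$ that can be
concatenated. This is at most $4|\A_1||\A_2|$. In the same way, the probability that
a bridge from $\A_1$ ends at $0$ and is followed by bridges from $\A_2$ and $\A_3$
is at most $16|\A_1||\A_2||\A_3|$.

Fix an orthogonal pair $(f,g)$. In the rest of the section all bridges are
$f$-bridges. Call a time $t$ a {\em junction} if
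\begin{itemize}
\item a bridge $[t^{--},t]$ of span $2a$ ends at $t$, and $g$ rises on its final
part $[t^-,t]$ of span $a$;
\item a bridge $[t,t^{++}]$ of span $2a$ starts at $t$, and $-g$ rises on its
initial part $[t,t^+]$ of span $a$.
\end{itemize}
Let $J$ be the probability that $0$ is a junction.

\begin{lem}\label{junc}
$J\ge\kappa\,|\A(f,g)|\,|\B(f,-g)|$.
\end{lem}

\pf The first and the last heading of a bridge satisfy $f(e)=1$, and at most two
headings do so. Choose $e$ such that the bridges from $\A(f,g)$ with last heading
$e$ carry at least half of the rate of this family. Choose $e'$ in the same way for
the first headings of the bridges from $\B(f,-g)$.

If $e=e'$, the claim follows from (\ref{two}). Otherwise $e$ and $e'$ are
perpendicular, and the path $(e,e')$ is a bridge of span $1$ and of weight at least
$\kappa$. Suppose that a bridge from $\A(f,g)$ ends at $0$ and is followed by $(e,e')$
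and by a bridge $\gamma'$ from $\B(f,-g)$. Then a bridge of span $2a+1$ starts at $0$,
and its initial part of span $a$ contains the initial part of span $a-1$ of $\gamma'$.
So $0$ is a junction. By (A3) this event has probability at least
$4\kappa\cdot\frac12|\A(f,g)|\cdot\frac12|\B(f,-g)|$.\qd

\begin{lem}\label{pairs}
If $s<t$ are junctions and the intervals $[s^-,s^+]$ and $[t^-,t^+]$ meet, then
$[s,t]$ is a bridge of span at most $2a$.
\end{lem}

\pf We have $t^-\le s^+$. At a common time of the two intervals the level is at most
$f_s+a$ and at least $f_t-a$. Hence
\begin{equation}\label{near}
f_t\le f_s+2a.
\end{equation}
If $t>s^{++}$, then $s^{++}\in[t^-,t)$. So the level $f_s+2a$ at time $s^{++}$ is less
than $f_t$, contrary to (\ref{near}). If $s<t^{--}$, then $t^{--}-1\in[s,s^+]$. So the
level $f_t-2a-1$ at time $t^{--}-1$ is at least $f_s$, again contrary to (\ref{near}).
Thus $[s,t]$ is contained in both bridges $[s,s^{++}]$ and $[t^{--},t]$. It follows
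that $f_s\le f_i<f_t$ for $s\le i<t$. Finally, $f_{s-1}=f_s-1$ because a bridge starts
at $s$.\qd

\begin{theo}\label{key}
For every orthogonal pair $(f,g)$,
\[
\kappa^2\,|\A(f,g)|^2\,|\B(f,-g)|^2\le32\,\rho_g(h)\,q_f(2a)^2\sum_{b=0}^{2a}q_f(b).
\]
\end{theo}

\pf If $t$ is a junction, then on $[t^-,t^+]$ a rise of $g$ is followed by a rise of
$-g$. By Lemma~\ref{three} this interval contains a $(g,h)$-peak. Let $\phi(t)$ be the
first one, and let $Z$ be the number of junctions $t$ with $\phi(t)=0$. Then
$\PP(Z>0)\le\rho_g(h)$. Moreover, (\ref{mtp}) gives $\EE Z=J$ and
\[
\EE Z^2=J+2\,\EE\,\#\{t>0:\ 0\mbox{ and }t\mbox{ are junctions and }\phi(t)=\phi(0)\}.
\]
By Lemma~\ref{pairs}, each $t$ counted here is the end of a bridge $[0,t]$ of some span
$b\in[1,2a]$. This bridge is preceded and followed by bridges of span $2a$. For a
given $b$, this has probability at most $16\,q_f(2a)^2q_f(b)$. Also
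$J\le4\,q_f(2a)^2\le16\,q_f(2a)^2q_f(0)$. Therefore
\[
\EE Z^2\le32\,q_f(2a)^2\sum_{b=0}^{2a}q_f(b).
\]
The Cauchy--Schwarz inequality gives $J^2\le\PP(Z>0)\,\EE Z^2$, and
Lemma~\ref{junc} finishes the proof.\qd

\section{Polynomial decay of the flux}\label{decay}

We now show that a fixed fraction of the mean flux $M$ is lost at each scale. Passing
from a gain at each scale to a power law is in the spirit of the tortuosity
estimates of M.~Aizenman and A.~Burchard \cite{AB}.

\begin{prop}\label{step}
Let $\eta=10^{-30}\kappa^2$. Then $M(4000h)\le(1-\eta)M(h)$ for every $h\ge1$.
\end{prop}

\pf Put $m=M(h)$, $a=60h$, $D=2000h$, and suppose that $M(2D)>(1-\eta)m$. Since $Q$
is nonincreasing, $2M(2D)\le M(D)+Q(D)\le m+Q(D)$. Hence
\[
Q(h)\ge Q(D)\ge(1-2\eta)m\ge m/2.
\]
Corollary~\ref{meanloss} now gives
\begin{equation}\label{few}
h\rho(h)\le4\eta m.
\end{equation}
In particular $16D\rho(h)\le128000\,\eta m\le Q(D)$. By Corollary~\ref{many} there is
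an orthogonal pair $(f,g)$ for which both $|\A(f,g)|$ and $|\B(f,-g)|$ are at least
$10^{-6}m/2$. On the other hand,
\[
q_f(2a)\le M(2a)\le m,\qquad\sum_{b=0}^{2a}q_f(b)\le(2a+1)M(2a+1)\le121\,hm.
\]
Inserting these bounds and (\ref{few}) into Theorem~\ref{key}, we obtain
\[
\frac{10^{-24}}{16}\,\kappa^2m^4\le32\cdot121\,h\rho(h)\,m^3\le15488\,\eta\,m^4.
\]
This implies $\eta\ge4\cdot10^{-30}\kappa^2$, a contradiction.\qd

\begin{theo}\label{main}
Let $(X_t)$ be a $\kappa$-admissible walk and let $\ep=10^{-32}\kappa^2$. Then for all
$b,n\ge1$,
\[
Q(b)\le4\,b^{-10\ep}\qquad\mbox{and}\qquad\EE X_n^*\le24\,n^{1-\ep}.
\]
Moreover, almost surely $X_n^*\le n^{1-\ep}$ for all sufficiently large $n$.
\end{theo}

\pf Put $\delta=10\ep=\eta/10$. As $\log4000<10$, we have $1-\eta\le4000^{-\delta}$.
If $4000^j\le b<4000^{j+1}$, then Proposition~\ref{step} yields
\[
Q(b)\le M(4000^j)\le3\cdot4000^{-j\delta}\le3\cdot4000^{\delta}\,b^{-\delta}
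\le4\,b^{-\delta}.
\]
Theorem~\ref{fluxdisp} with $b=\lceil n^{1/(1+\delta)}\rceil$ now gives
\[
\EE X_n^*\le24\,n^{1/(1+\delta)}\le24\,n^{1-5\ep}.
\]
By Markov's inequality, $\PP(X^*_{2^j}>2^{j(1-2\ep)})\le24\cdot2^{-3j\ep}$, which is
summable in $j$. Since $X_n^*$ is nondecreasing, the Borel--Cantelli lemma shows that
almost surely $X_n^*\le(2n)^{1-2\ep}\le n^{1-\ep}$ for all large $n$.\qd

For the ant, the law of $(X_n^*)$ does not depend on the initial heading, and
$X_n^*\le n$. So Lemma~\ref{adm} and Theorem~\ref{main} give our first main result.

\begin{cor}\label{ant}
Consider an ant with $k$ colours on the uniform board, with any initial heading, and
let $\ep=10^{-32}k^{-2}$. Then
\[
\EE X_n^*\le24\,n^{1-\ep},\qquad\EE(X_n^*)^2\le24\,n^{2-\ep}\qquad(n\ge1),
\]
and almost surely $X_n^*\le n^{1-\ep}$ for all sufficiently large $n$. An ant which
enters a vertical strip of $b$ columns leaves it through the opposite side with
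probability at most $16\,b^{-10\ep}$. $\blacksquare$
\end{cor}

\section{Non-uniform case}

In this section the ant moves on a random board with an arbitrary law $\pi$, and
$p>0$ denotes the smallest probability of a colour. The headings need no longer form
a stationary sequence. Instead we use the fact that, on reaching a new column, the
ant faces an untouched half-plane. This method comes from the theory of random walks
in random environment (S.~Kalikow \cite{Ka}, A.-S.~Sznitman and M.~Zerner \cite{SZ}).
The Markov property available there is replaced by Lemma~\ref{fresh} below.

Let $\PP_e$ be the law of the ant with initial heading $e$. Statements made about
$\PP$, or said to hold almost surely, are asserted for each of the four measures
$\PP_e$. Let $\F_n$ be the $\sigma$-algebra generated by the initial colours of the
cells $X_0,\ldots,X_{n-1}$. It determines the trajectory up to time $n$.

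Put $H=\{z\in\Z^2:x(z)\ge0\}$. A measurable set $G$ of trajectories is called
{\em one-sided} if, for the ant with initial heading $e_1$, membership in $G$ depends
only on the initial colours in $H$. Examples are
\[
G_L=\{\mbox{the column $L$ is visited before the column $-1$}\},\qquad
G_\infty=\{x_t\ge0\mbox{ for all }t\ge0\},
\]
and every measurable subset of $G_\infty$. Denote by $G(n)$ the event that $\xi_n=e_1$
and $(X_{n+t}-X_n)_{t\ge0}\in G$.

\begin{lem}\label{fresh}
Let $G$ be one-sided. On the event that at most $j$ of the cells $X_0,\ldots,X_{n-1}$
lie in $X_n+H$, we have
\[
\PP(G(n)\mid\F_n)\le p^{-j}\,\PP_{e_1}(G).
\]
Equality holds if $j=0$ and $\xi_n=e_1$.
\end{lem}

\pf Given $\F_n$, the current colours of the cells $X_0,\ldots,X_{n-1}$ are known, and
all other colours are independent with law $\pi$. Thus the law of $\omega_n$ on $X_n+H$
is the product measure conditioned on the values of at most $j$ colours. The
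conditioning event has probability at least $p^j$.\qd

The second case in the next proof is the corner argument of \cite{BT}.

\begin{lem}\label{col}
Almost surely, either $x_t\to+\infty$, or $x_t\to-\infty$, or every column is visited
infinitely often.
\end{lem}

\pf It is enough to show that almost surely, if the column $m$ is visited infinitely
often, then so is the column $m+1$. The argument for $m-1$ is the same. Horizontal and
vertical steps alternate, and so does the parity of $x_t+y_t$. Hence a given cell is
either always entered horizontally or always entered vertically.

Suppose first that infinitely many different cells of the column $m$ are visited. A
cell entered horizontally is left vertically, so infinitely many of these cells are
entered vertically. At the first visit to such a cell the next step is $e_1$ with
conditional probability at least $p$. By the conditional Borel--Cantelli lemma, this
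step is almost surely taken infinitely often.

Suppose now that only finitely many cells of the column $m$ are visited, and let $z$
be the highest one that is visited infinitely often. If the column $m+1$ is visited
only finitely often, then all late passages through $z$ use its southern and western
edges. The axis along which $z$ is entered is fixed, so the ant eventually always makes
the same turn at $z$. This is impossible, because the colour of $z$ runs cyclically
through all values and both letters occur in $w$.\qd

Let $T_m$, $m\ge1$, be the time of the first visit to the column $m$. If $T_m=n$, then
$\xi_n=e_1$ and Lemma~\ref{fresh} applies with $j=0$.

\begin{theo}\label{lines}
We have $\PP_{e_1}(G_\infty)=0$. On every random board, the ant almost surely visits
every row and every column infinitely often.
\end{theo}

\pf For $e\in\He$ let $A(e)$ be the event that $\langle X_t,e\rangle\to+\infty$. Suppose
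that $\alpha=\PP_{e_1}(G_\infty)>0$. For $m\ge N\ge1$, Lemma~\ref{fresh} gives
\[
\PP(\liminf_{t\to\infty}x_t\ge N\mid\F_{T_m})\ge\alpha\qquad\mbox{on }\{T_m<\infty\}.
\]
By L\'evy's zero--one law, $\{\sup_tx_t=\infty\}\subset A(e_1)$ almost surely. So the third
alternative of Lemma~\ref{col} has probability zero, and $A(e_1)\cup A(-e_1)$ holds almost
surely. By rotation, $A(e_2)\cup A(-e_2)$ holds almost surely as well.

It follows that for some $e\in\{e_2,-e_2\}$ the one-sided set $G=G_\infty\cap A(e)$ has
positive $\PP_{e_1}$-probability. Lemma~\ref{fresh} shows that
\[
\PP(A(e)\mid\F_{T_m})\ge\PP_{e_1}(G)\qquad\mbox{on }\{T_m<\infty\}.
\]
Using L\'evy's law again, we get $A(e_1)\subset A(e)$ almost surely. The quarter-turn which
takes $e_1$ to $e$ takes $e$ to $-e_1$, so also $A(e)\subset A(-e_1)$ almost surely. Since
$A(e_1)$ and $A(-e_1)$ are disjoint, $A(e_1)$ is a null event. By rotation so is $A(-e_1)$,
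which is a contradiction. Thus $\alpha=0$.

On $A(e_1)$ there is a last visit to the column $0$, so $G_\infty(n)$ occurs for some $n$.
By Lemma~\ref{fresh} each event $G_\infty(n)$ has probability at most $p^{-n}\alpha=0$. Hence
$A(e_1)$ is null, and by rotation all four events $A(e)$ are null. Lemma~\ref{col} gives the
claim for columns, and a rotation gives it for rows.\qd

The counting argument in the following proof is adapted from M.~Zerner \cite{Ze}.

\begin{theo}\label{speed}
On every random board, $X_n^*/n\to0$ almost surely.
\end{theo}

\pf By Theorem~\ref{lines} all the times $T_m$ are almost surely finite. By rotational
symmetry it suffices to prove that $T_m/m\to\infty$ almost surely. The sets $G_L$ decrease
and their intersection lies in $G_\infty$, so $\PP_{e_1}(G_L)\to0$.

Fix an integer $K\ge1$. Put $c_0=0$. Given $c_j$, choose $L_j>c_j$ such that
\[
(c_j+1)\,p^{-c_j}\,\PP_{e_1}(G_{L_j})\le1/4,
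\]
and put $c_{j+1}=4KL_j$. For $m\ge1$ let $s_j(m)$ be the time which follows the last visit
to the column $m-1$ before $T_{m+L_j}$. At this time the ant is in the column $m$, and the
event $G_{L_j}(s_j(m))$ occurs. Set
\[
E_j(m)=\{s_j(m)\le T_m+c_j\}.
\]
Before time $T_m+i$ at most $i$ cells with $x\ge m$ have been visited. Therefore
Lemma~\ref{fresh} gives $\PP(E_j(m)\mid\F_{T_m})\le1/4$. Moreover
$E_j(m)\in\F_{T_{m+L_j}}$. Applying the strong law for bounded martingale differences to
each residue class of $m$ modulo $L_j$, we find that almost surely
\begin{equation}\label{dens}
\limsup_{N\to\infty}\frac1N\,\#\{m\le N:E_j(m)\mbox{ occurs}\}\le\frac14
\qquad\mbox{for every }j.
\end{equation}

Take a trajectory satisfying (\ref{dens}), and suppose that $T_N\le KN$ for infinitely many
$N$. For such $N$,
\[
\sum_{m=1}^{N-L_j}(T_{m+L_j}-T_m)\le L_jT_N\le KL_jN.
\]
So at most $N/4$ terms of this sum exceed $c_{j+1}$. In view of (\ref{dens}), for each fixed
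$j$ there are at least $N/2-o(N)$ values $m\le N-L_j$ for which
\[
T_m+c_j<s_j(m)\le T_m+c_{j+1}.
\]
The corresponding times $s_j(m)$ lie in $[1,T_N]$. They are distinct for distinct pairs
$(m,j)$, since the column occupied at such a time determines $m$, and the last display then
determines $j$. Taking $j=0,\ldots,2K$ we obtain
\[
T_N\ge(2K+1)N/2-o(N),
\]
which contradicts $T_N\le KN$ for large $N$. Hence $T_N>KN$ for all large $N$, almost surely.
As $K$ is arbitrary, the theorem follows.\qd

\section{Lattice gases with empty sites}

Sections 2--6 do not require the particle to turn at every step. So they also apply to the
flipping lattice gases of \cite{RC,WC} in which only some of the cells carry a scatterer.

Let $0<\beta\le1$. Each cell of $\Z^2$, independently of the others, is empty with
probability $1-\beta$ and carries one of two scatterers with probability $\beta/2$ each. In
the {\em flipping rotator} model the two scatterers turn the particle to the left and to the
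right. In the {\em flipping mirror} model they are the two diagonal mirrors. The particle goes
straight through an empty cell. After each collision the scatterer is replaced by one of the
other kind.

\begin{theo}
In both models, with $\ep=10^{-32}\beta^2/4$, we have $\EE X_n^*\le24\,n^{1-\ep}$ for all
$n\ge1$, and almost surely $X_n^*\le n^{1-\ep}$ for all sufficiently large $n$.
\end{theo}

\pf We may take the initial heading uniform, and we check that the walk is
$(\beta/2)$-admissible. Each state of a cell acts on $\He$ by a permutation, and exchanging
the two scatterers preserves the law of the state. Hence one step, seen from the particle, is
a measure-preserving bijection, and (A1) follows as in Lemma~\ref{adm}. A quarter-turn of the
plane preserves each rotator and exchanges the two mirrors. So it preserves the law of the
board, which gives (A2). The passages of a path through a cell impose a condition on the
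initial state of that cell only, which gives (A3). Finally, any prescribed left or right turn
is produced by exactly one of the two scatterers, so (A4) holds with $\kappa=\beta/2$.
Theorem~\ref{main} now applies.\qd

\end{document}
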